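# Limit points of a normalized random walk: Kesten's problem and the square-root threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n$ be a random walk in $\mathbb R^d$ whose steps span $\mathbb R^d$, with no moment assumptions. We prove that $S_n/\sqrt n$ almost surely either has no finite limit point or is dense in $\mathbb R^d$. The square root is the exact threshold: for every regularly varying normalization that is not $O(\sqrt n)$, every closed set is the set of finite limit points of some walk. In dimension one we list all possible limit sets of $S_n/n^\alpha$ for every $\alpha>0$, which settles a problem of Kesten from 1970.

## 1. Introduction

Let $X,X_1,X_2,\dots$ be i.i.d. in $\mathbb R^d$ with law $F$. Put $S_0=0$, $S_n=X_1+\dots+X_n$ and $\mathcal F_n=\sigma(X_1,\dots,X_n)$. A *norming function* is a nondecreasing $\gamma:[0,\infty)\to(0,\infty)$ that is regularly varying at infinity with some index $\alpha>0$.

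By the Hewitt–Savage law, the set of limit points of $S_n/\gamma(n)$ in $\mathbb R^d$ is almost surely equal to a nonrandom closed set $B=B(F,\gamma)$ [K70]. When $d=1$, we write $\overline B$ for the corresponding set in $\overline{\mathbb R}=[-\infty,\infty]$. Kesten [K70, K72] asked which sets can occur for $\gamma(n)=n^\alpha$.

### Previous results

* For $d=1$ and $\alpha=1$, Kesten proved that $\overline B$ is a single point or contains $\pm\infty$, and that every closed set containing $\pm\infty$ occurs. See [K70], or [G, §3.3] for the statement.
* For $d=1$, $X\not\equiv0$ and $\alpha<1/2$, he proved that one finite limit point forces $\overline B=\overline{\mathbb R}$. For $\alpha=1/2$ he obtained a half-line of limit points and conjectured the whole line [K70]. (The statements in this item are quoted from memory. No proof below uses them.)
* Erickson [E76, E00] showed that every closed subset of $\mathbb R^d$ occurs for $\gamma(n)=n$. He remarked in [E76] that this "seems to be a property not shared by most other normalizing sequences".
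* Erickson and Kesten [EK] classified the *strong* limit points, which are those attained along nonrandom subsequences. Mijnheer [M] found the limit sets for positive steps attracted to a stable law of index $1/\alpha<1$. Kesten and Maller [KM] gave criteria for $\infty\in\overline B$. Kesten [K78] showed that $B=\varnothing$ for genuinely $d$-dimensional walks when $d\ge3$ and $\alpha<1/2$.

See [G, LW] for surveys.

### Results

**Theorem 1.** *Let $\gamma$ be a norming function with $\gamma(t)=O(\sqrt t)$. For every law $F$ on $\mathbb R^d$, the set $B(F,\gamma)$ is either empty or equal to the linear span of the support of $F$.*

The case $d=1$, $\gamma(n)=\sqrt n$ is Kesten's conjecture. In particular, $S_n/\sqrt n$ is almost surely dense in $\mathbb R$ for every nonzero recurrent walk on the line.

**Theorem 2.** *Let $\gamma$ be a norming function with $\limsup_{t\to\infty}\gamma(t)/\sqrt t=\infty$. For every closed set $\mathcal C\subset\mathbb R^d$ there is a law $F$, whose support spans $\mathbb R^d$, such that $B(F,\gamma)=\mathcal C$. When $d=1$, this law has $\overline B=\mathcal C\cup\{-\infty,\infty\}$.*

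**Theorem 3.** *Let $d=1$ and $\gamma(n)=n^\alpha$. As $F$ ranges over all laws other than the point mass at $0$, the sets $\overline B$ that occur are exactly the following sets and their reflections in $0$.*

| Exponent | Sets containing both $\pm\infty$ | Other sets |
|---|---|---|
| $0<\alpha\le\frac12$ | $\{-\infty,\infty\}$ and $\overline{\mathbb R}$ | $\{\infty\}$ |
| $\frac12<\alpha<1$ | all closed ones | $\{0\}$, $\{\infty\}$, and $[c,\infty]$ with $-\infty<c\le0$ |
| $\alpha=1$ (Kesten) | all closed ones | all singletons |
| $\alpha>1$ | all closed ones | $\{0\}$, $\{\infty\}$, and $[c,\infty]$ with $0\le c<\infty$ |

To my knowledge, the following are new: Theorem 1 at the critical scale $\sqrt n$, in every dimension; Theorem 2 beyond linear normalization; and the classification in Theorem 3 for all $\alpha\ge1/2$ with $\alpha\ne1$.

### Method

Fukker, Györfi and Kevei [FGK] decompose a St. Petersburg sum according to the value and multiplicity of its maximum. Given these, the sum is a known quantity plus a light-tailed truncated sum. The law therefore splits into "lobes", whose positions are set by the largest terms.

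Our construction has a similar structure. To prove Theorem 2, we design the largest terms so that the lobes fall at prescribed places. After compensation, the truncated sum gives each lobe a width of order $\sqrt n$, and this produces the threshold. For Theorem 3 we condition on an extreme increment and rearrange the remaining ones.

Theorem 1 says that no choice of large terms can overcome this width. It requires an additional tool, the gradient estimate in Proposition 7. There the truncated increments control the gradient, and arbitrary large increments are handled by computing one covariance in two ways.

## 2. Proof of Theorem 1

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(F)$.

### 2.1 Two standard lemmas

Put $G(T,r)=\sum_{0\le n\le T}P(|S_n|\le r)$.

**Lemma 4.** *If $I\subset[0,\infty)$ is an interval of length at most $T$, and $A$ is a Borel set of diameter at most $r$, then*
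$$\sum_{n\in I}P(S_n\in A)\le P(S_n\in A\text{ for some }n\in I)\,G(T,r).$$
*Consequently $G(T,r)\le C(\delta,d)\,G(\delta T,\delta r)$ for $0<\delta\le1$.*

*Proof.* Apply the strong Markov property at the first visit to $A$ during $I$. For the second claim, cover $[0,T]$ by intervals of length $\delta T$ and the ball of radius $r$ by sets of diameter $\delta r$. ∎

The next lemma uses Hoeffding's decomposition [H], in the manner of [DKS].

**Lemma 5.** *Let $\Phi$ be a square-integrable function of $(X_i)$ that is symmetric in $X_1,\dots,X_M$. Put $V(x)=E[\Phi\mid X_1=x]-E\Phi$. Then $M\|V\|^2\le\operatorname{Var}\Phi$, and for $1\le m\le M$,*
$$E[\Phi\mid\mathcal F_m]=E\Phi+\sum_{i\le m}V(X_i)+R,\qquad ER^2\le (m/M)^2\operatorname{Var}\Phi .$$

*Proof.* Write
$$E[\Phi\mid\mathcal F_M]-E\Phi=\sum_{\varnothing\ne A\subset\{1,\dots,M\}}h_{|A|}\big((X_i)_{i\in A}\big),$$
where $h_1=V$ and each $h_j$ is symmetric and integrates to zero in each variable. The terms are orthogonal, so $\sum_j\binom Mj Eh_j^2\le\operatorname{Var}\Phi$. Conditioning on $\mathcal F_m$ keeps exactly the terms with $A\subset\{1,\dots,m\}$. Hence $ER^2=\sum_{j\ge2}\binom mjEh_j^2$. Finally, $\binom mj\le(m/M)^j\binom Mj$. ∎

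### 2.2 A series criterion

By restricting to a subspace, we may assume that the support of $F$ spans $\mathbb R^d$. The case $X\equiv0$ is trivial.

Fix $\varepsilon\in(0,1/4]$ and $\theta\in[1,2]$. For $k\ge1$ put
$$T_k=\theta2^k,\qquad r_k=\gamma(T_k),\qquad G_k=G(2T_k,r_k).$$
Since $\gamma(t)=O(\sqrt t)$ and $r_{k+1}/r_k\to2^\alpha>1$, there are $C<\infty$ and $\rho<1$ such that, for $k\le l$,
$$r_k^2\le CT_k,\qquad r_k/r_l\le C\rho^{\,l-k},\qquad \sqrt{T_k/T_l}\le\rho^{\,l-k}.\tag{1}$$

Choose two cutoff functions with values in $[0,1]$:

* $\chi$ is Lipschitz on $\mathbb R$, vanishes outside $(1,1+\varepsilon)$, and equals $1$ on $[1+\varepsilon/4,1+3\varepsilon/4]$;
* $\varphi$ is smooth on $\mathbb R^d$, vanishes for $|x|\ge\varepsilon$, and equals $1$ for $|x|\le\varepsilon/2$.

For $a\in\mathbb R^d$ define
$$\xi_{k,n}=\frac1{G_k}\,\chi\Big(\frac n{T_k}\Big)\,\varphi\Big(\frac{S_n}{r_k}-a\Big),\qquad \Phi_k=\sum_n\xi_{k,n},\qquad q_k(a)=E\Phi_k .$$
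The following is a smoothed form of Kesten's series criterion [K70].

**Lemma 6.**

(a) *If $B\neq\varnothing$, then for every $\varepsilon$ there are $\theta$ and $a$ with $\sum_kq_k(a)=\infty$.*

(b) *If $\sum_kq_k(b)=\infty$, then $B$ contains a point $s^{-\alpha}b'$ with $|s-1|\le\varepsilon$ and $|b'-b|\le2\varepsilon$.*

*Proof.* (a) Let $E_k(\theta,a)$ be the event that $|S_n-ar_k|\le\varepsilon r_k/4$ for some $n\in[(1+\varepsilon/4)T_k,(1+\varepsilon/2)T_k]$. Finitely many values of $\theta$ suffice for these time intervals to cover all large integers. On each interval, $\gamma(n)\le Cr_k$.

Since $B\ne\varnothing$, the sequence $S_n/\gamma(n)$ visits a fixed ball infinitely often. A finite covering of a ball therefore gives a pair $(\theta,a)$ with $P(E_k(\theta,a)\text{ i.o.})>0$. For this pair, $\sum_kP(E_k)=\infty$. The strong Markov property and Lemma 4 give
$$q_k(a)\ge P(E_k)\,\frac{G(\varepsilon T_k/4,\ \varepsilon r_k/4)}{G_k}\ge c\,P(E_k),$$
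where $c>0$ does not depend on $k$.

(b) Define
$$\begin{aligned}
H_k&=\{|S_n-br_k|\le\varepsilon r_k\text{ for some }n\in[T_k,(1+\varepsilon)T_k]\},\\
H_k^*&=\{|S_n-br_k|\le2\varepsilon r_k\text{ for some }n\in[(1-\varepsilon)T_k,(1+\varepsilon)T_k]\}.
\end{aligned}$$
Lemma 4 gives $q_k(b)\le P(H_k)$, so $\sum_kP(H_k)=\infty$. By compactness and regular variation, it suffices to prove that $P(H_k^*\text{ i.o.})>0$.

Suppose this probability is zero. Choose $j$ so large that $P(\bigcup_{l\ge j}H_l^*)\le1/2$ and, whenever $l\ge k+j$,
$$(1+\varepsilon)T_k\le\varepsilon T_l,\qquad(|b|+\varepsilon)r_k\le\varepsilon r_l .$$
On $H_k$, let $\tau$ be the first time that realizes $H_k$. If $H_l$ also occurs for some $l\ge k+j$, then the walk $(S_{\tau+n}-S_\tau)_n$ realizes $H_l^*$. Hence
$$P\Big(H_k\setminus\bigcup_{l\ge k+j}H_l\Big)\ge\tfrac12P(H_k).$$
Each outcome belongs to at most $j$ of the events on the left. Thus $\sum_kP(H_k)\le2j$, a contradiction. ∎

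### 2.3 The gradient estimate

**Proposition 7.** *Put $J_N(a)=\sum_{k\le N}q_k(a)$. For every $K$ there is a constant $C$, independent of $N$, such that*
$$|\nabla J_N(a)|\le C\,(1+J_N(a))\qquad\text{for }|a|\le K.$$

*Proof.* Fix $a$ with $|a|\le K$, and write $q_k=q_k(a)$ and $D_k=-\nabla q_k(a)$. All constants below, including those in $O(\cdot)$, are uniform in $a$ and in all indices.

For integers $m\ge0$ and $x\in\mathbb R^d$, define
$$u_k(m,x)=\frac1{G_k}\sum_{j\ge0}\chi\Big(\frac{m+j}{T_k}\Big)\,E\varphi\Big(\frac{x+S_j}{r_k}-a\Big).$$
Then $u_k(m,S_m)=E[\sum_{n\ge m}\xi_{k,n}\mid\mathcal F_m]$. This equals $E[\Phi_k\mid\mathcal F_m]$ when $m\le T_k$. Also $u_k(0,x)=q_k(a-x/r_k)$.

Only terms with $j\le2T_k$ contribute to $u_k$. In each term, $\varphi$ and its derivatives vanish unless $S_j$ lies in a ball of diameter at most $r_k$ that does not depend on $j$. Lemma 4 therefore gives
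$$0\le u_k\le1,\qquad|\nabla_x^2u_k(0,x)|\le \frac C{r_k^2},\qquad|u_k(m,x)-u_k(0,x)|\le \frac{Cm}{T_k}.$$
By Taylor's formula,
$$u_k(m,x)=q_k+\frac{x\cdot D_k}{r_k}+O\Big(\frac{|x|^2}{r_k^2}+\frac m{T_k}\Big).\tag{2}$$
Moreover,
$$E\Phi_k^2\le2\sum_nE\big[\xi_{k,n}\,u_k(n,S_n)\big]\le2q_k.\tag{3}$$

Put $V_k(x)=u_k(1,x)-q_k$ and $g_k=r_kV_k$. Thus $V_k$ is the function associated with $\Phi_k$ in Lemma 5. For a finite set $I$ of indices, write $g_I=\sum_{k\in I}g_k$ and $D_I=\sum_{k\in I}D_k$.

**Step 1: truncated increments control the gradient.** Choose $x_0$ such that the matrix $E[XX^{\mathsf T};|X|\le x_0]$ is positive definite. By (2), for $|x|\le x_0$,
$$|g_k(x)-x\cdot D_k|\le C\Big(\frac1{r_k}+\frac{r_k}{T_k}\Big).$$
The right side is summable in $k$ by (1). Hence $|g_I(x)-x\cdot D_I|\le C$ for $|x|\le x_0$, uniformly in $I$. Integrating $(x\cdot D_I)^2$ over $\{|x|\le x_0\}$ with respect to $F$ gives
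$$|D_I|^2\le C\,(1+\|g_I\|^2).\tag{4}$$

**Step 2: diagonal terms.** The variable $\Phi_k$ is symmetric in the first $\lfloor T_k\rfloor$ increments. Lemma 5, (3) and (1) give
$$\|g_k\|^2\le \frac{2r_k^2\,q_k}{\lfloor T_k\rfloor}\le Cq_k.\tag{5}$$

**Step 3: off-diagonal terms.** Define
$$\Psi_k=\sum_{n\ge1}\frac{T_k}n\,\xi_{k,n},\qquad w_k=r_k\sum_{n\ge1}\frac1n\,E[\xi_{k,n}S_n]\in\mathbb R^d .$$
If $\xi_{k,n}\ne0$, then $T_k<n<(1+\varepsilon)T_k$ and $|S_n|\le(K+1)r_k$. Therefore
$$0\le\Psi_k\le\Phi_k,\qquad|w_k|\le(K+1)\frac{r_k^2}{T_k}\,q_k\le Cq_k.\tag{6}$$
For $k<l$ we compute $\operatorname{Cov}(\Psi_k,\Phi_l)$ in two ways.

First put $m=\lfloor(1+\varepsilon)T_k\rfloor$ and $M=\lfloor T_l\rfloor\ge m$. The variable $\Psi_k$ is $\mathcal F_m$-measurable. For $n\le m$, the variable $\xi_{k,n}$ is a symmetric function of $X_1,\dots,X_n$. Since $EV_l(X)=0$,
$$E\Big[\xi_{k,n}\sum_{i\le m}V_l(X_i)\Big]=n\,E[\xi_{k,n}V_l(X_1)].$$
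The factor $n$ cancels the weight $1/n$ in $\Psi_k$, so
$$E\Big[\Psi_k\sum_{i\le m}V_l(X_i)\Big]=T_k\,E[\Phi_kV_l(X_1)]=T_k\langle V_k,V_l\rangle .$$
Apply Lemma 5 to $\Phi_l$. By Cauchy–Schwarz, (3) and (6), the remainder satisfies $|E[\Psi_kR]|\le2(m/M)\sqrt{q_kq_l}$. Thus
$$\operatorname{Cov}(\Psi_k,\Phi_l)=\frac{T_k}{r_kr_l}\langle g_k,g_l\rangle+O\Big(\frac{T_k}{T_l}(q_k+q_l)\Big).\tag{7}$$

Second, condition the $n$th term of $\Psi_k$ on $\mathcal F_n$ and use (2):
$$\begin{aligned}
\operatorname{Cov}(\Psi_k,\Phi_l)&=\sum_{n\ge1}\frac{T_k}n\,E\big[\xi_{k,n}\,(u_l(n,S_n)-q_l)\big]\\
&=\frac{T_k}{r_kr_l}\,w_k\cdot D_l+O\Big(q_k\Big(\frac{r_k^2}{r_l^2}+\frac{T_k}{T_l}\Big)\Big).
\end{aligned}\tag{8}$$

Equate (7) and (8), and multiply by $r_kr_l/T_k$. The resulting error is at most a constant times
$$q_k\,\frac{r_k^2}{T_k}\,\frac{r_k}{r_l}+(q_k+q_l)\frac{r_kr_l}{T_l}.$$
By (1), we obtain
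$$\langle g_k,g_l\rangle=w_k\cdot D_l+O\big(\rho^{\,l-k}(q_k+q_l)\big)\qquad(k<l).\tag{9}$$
Note that $w_k$ does not depend on $l$.

**Step 4: summation.** Write $J=J_N(a)$ and $D^*=\max_{1\le i\le N}|D_{\{i,\dots,N\}}|$. For $I=\{i,\dots,N\}$, equations (5), (9) and (6) give
$$\|g_I\|^2\le CJ+2\sum_{k\in I}w_k\cdot D_{\{k+1,\dots,N\}}\le CJ\,(1+D^*).$$
By (4), $(D^*)^2\le C(1+J+JD^*)$. Hence $D^*\le C(1+J)$. Since $|\nabla J_N(a)|\le D^*$, the proposition follows. ∎

### 2.4 Conclusion

Suppose $B\ne\varnothing$, and fix $b\in\mathbb R^d$ and $\varepsilon$. Lemma 6(a) provides $\theta$ and $a$ with $J_N(a)\to\infty$. By Proposition 7, the functions $\log(1+J_N)$ are Lipschitz, uniformly in $N$, on a ball containing $a$ and $b$. Hence $J_N(b)\to\infty$.

Apply Lemma 6(b) and let $\varepsilon\to0$. Since $B$ is closed, $b\in B$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

We construct a compound Poisson process $Z$ with total jump rate at most $1$. Let $F$ be its jump measure, with the remaining mass placed at $0$. Then $Z$ has the law of $(S_{N(t)})_{t\ge0}$, where $N$ is an independent Poisson process of rate $1$. Since $\gamma(N(t))/\gamma(t)\to1$ almost surely, $Z_t/\gamma(t)$ and $S_n/\gamma(n)$ have the same limit set.

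The construction lets one rare jump cancel many frequent ones, in the spirit of the constructions for $\gamma(n)=n$ in [K70, E76]. To reach the square-root scale, the frequent jumps must also cancel the drift of all lower levels.

### 3.1 The process

If $\mathcal C\ne\varnothing$, choose a sequence $(c_i)_{i\ge0}$ that is dense in $\mathcal C$, and put $b_j=c_i$ when $j$ is $2^i$ times an odd number. If $\mathcal C=\varnothing$, put $b_j=je_1$, where $e_1,\dots,e_d$ is the standard basis. Let $\delta_j=1/(20j)$.

Let $Z^0$ jump at rate $1/4$, with jumps uniform on $\{e_1,\dots,e_d\}$. This ensures that the support of $F$ spans $\mathbb R^d$.

Level $j\ge1$ has parameters $p_j>0$, $y_j\in\mathbb N$ and $M_j>0$. It uses Poisson processes $U_j$ and $W_j$ with rates $p_j$ and $\delta_jp_j/y_j$. All these processes and $Z^0$ are independent. Put $t_j=y_j/p_j$ and $\mu_{j-1}=EZ_1^{j-1}$, and define
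$$Z^j_t=Z_t^{j-1}+\Big(M_je_1-\frac{\mu_{j-1}}{p_j}\Big)U_j(t)+\big(b_j\gamma(t_j)-y_jM_je_1\big)W_j(t).$$
Equivalently,
$$Z_t^j=M_j\Delta_j(t)\,e_1+b_j\gamma(t_j)W_j(t)+R_j(t),\tag{10}$$
where
$$\Delta_j=U_j-y_jW_j,\qquad R_j=Z^{j-1}-\frac{\mu_{j-1}}{p_j}U_j .$$

Formula (10) resembles the decomposition in [FGK]. The multiplicities of the top-level jumps select a lobe, and $R_j$ is the position within it. The process $R_j$ is a centered compound Poisson process with bounded jumps. Its law depends only on $p_j$ and the lower levels.

Let $\tau_j$ be the first jump time of $U_j$. Start with $p_1=1/8$. Given $p_j$ and the lower levels, make the following choices in order.

**(i)** Choose an integer $y_j\ge2^j$ such that, with probability at least $1-2^{-j}$,
$$|t-t_j|\le \frac{t_j}j\ \text{ whenever }U_j(t)=y_j,\qquad\text{and}\qquad\sup_{t\le2t_j}|R_j(t)|\le\frac{\gamma(t_j)}j .\tag{11}$$
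The first condition has probability tending to $1$ as $y_j\to\infty$, by the law of large numbers. By Doob's inequality, the second fails with probability at most $C_jt_j/\gamma(t_j)^2$, where $C_j$ does not depend on $y_j$. This bound tends to zero along a sequence of integers $y_j$, because $\gamma$ is nondecreasing and is not $O(\sqrt t)$.

**(ii)** Choose $p_{j+1}\le2^{-j}p_j$ so small that, with probability at least $1-2^{-j}$,
$$\tau_{j+1}>2t_j.\tag{12}$$

**(iii)** Choose $M_j$ so large that, with probability at least $1-2^{-j}$,
$$M_j\ge\sup_{t\le\tau_{j+1}}\Big(j\gamma(t)+|b_j|\gamma(t_j)W_j(t)+|R_j(t)|\Big).\tag{13}$$
This is possible because the supremum is almost surely finite and its law has already been fixed.

The total jump rate is at most $1/4+2\sum_jp_j\le3/4$. Thus $Z=\lim_jZ^j$ is a well-defined compound Poisson process.

### 3.2 Its limit points

Comparing rates shows that the first jump among all levels $i\ge j$ is a jump of $U_j$, except with probability at most $5\cdot2^{-j}$. By Borel–Cantelli, this property and (11)–(13) almost surely hold for all large $j$. For such $j$,
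$$Z_t=Z^j_t\quad\text{and}\quad U_j(t)\ge1\qquad\text{for }t\in I_j:=[\tau_j,\tau_{j+1}).$$
The bounded intervals $I_j$ cover all large times.

Let $t\in I_j$. If the integer $\Delta_j(t)$ is nonzero, then (10) and (13) give
$$|Z_t|\ge j\gamma(t).\tag{14}$$
When $d=1$, the sign of $Z_t$ is then that of $\Delta_j(t)$.

If $\Delta_j(t)=0$, then $(U_j(t),W_j(t))=(my_j,m)$ for some $m\ge1$. Writing $y=y_j$ and $\delta=\delta_j$, the probability that $(U_j,W_j)$ ever visits this state is
$$\pi_{j,m}=\binom{m(y+1)}m\Big(\frac\delta{y+\delta}\Big)^m\Big(\frac y{y+\delta}\Big)^{my}.$$
In particular,
$$\pi_{j,1}\ge\delta_j\mathrm e^{-\delta_j},\qquad\pi_{j,m}\le(2\mathrm e\delta_j)^m .$$
Hence $\sum_j\sum_{m\ge2}\pi_{j,m}<\infty$, and almost surely only $m=1$ is possible for large $j$.

By (11) and (12), any time $t$ spent at $(y_j,1)$ lies in $I_j$. At such a time, (10) and (11) give
$$\frac{Z_t}{\gamma(t)}=(1+o(1))\big(b_j+O(1/j)\big).\tag{15}$$
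By (14) and (15), every finite limit point of $Z_t/\gamma(t)$ is a limit point of $(b_j)$, and so lies in $\mathcal C$.

Conversely, the events that $(U_j,W_j)$ visits $(y_j,1)$ are independent. For each $i$, their probabilities have a divergent sum over the odd multiples $j$ of $2^i$. By the second Borel–Cantelli lemma and (15), every $c_i$ is a limit point. Thus $B=\mathcal C$.

Finally let $d=1$. For large $j$ we have $\Delta_j(\tau_j)=1$, so $\infty\in\overline B$. The state $(y_j-1,1)$ is visited with probability $\delta_j(1+\delta_j/y_j)^{-y_j}\ge\delta_j\mathrm e^{-\delta_j}$, and hence for infinitely many $j$. For large $j$ such a visit occurs during $I_j$, and it has $\Delta_j=-1$. So $-\infty\in\overline B$. ∎

## 4. Proof of Theorem 3

The row $\alpha=1$ is Kesten's theorem stated in the introduction, together with the strong law of large numbers. Assume from now on that $\alpha\ne1$. Let $c=\liminf S_n/n^\alpha$, which is almost surely constant.

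### 4.1 Conditioning on an extreme increment

Let $\mathcal E_n$ be the $\sigma$-field of events invariant under permutations of $X_1,\dots,X_n$. These $\sigma$-fields decrease in $n$. Given $\mathcal E_n$, the first $n$ increments appear in uniformly random order.

**Lemma 8.** *Let $A_n\in\mathcal E_n$, let $H_m$ be events, and let $\kappa>0$. Suppose that for all large $n$,*
$$P\Big(\bigcup_{m\ge\kappa n}H_m\,\Big|\,\mathcal E_n\Big)\ge\kappa\quad\text{on }A_n .$$
*Then $P(H_m\text{ i.o.})\ge\kappa P(A_n\text{ i.o.})$.*

*Proof.* For $N\le n\le N'$, the events $A_n\setminus\bigcup_{n<n'\le N'}A_{n'}$ are disjoint, and the $n$th belongs to $\mathcal E_n$. Summing over them gives, for large $N$,
$$P\Big(\bigcup_{m\ge\kappa N}H_m\Big)\ge\kappa P\Big(\bigcup_{N\le n\le N'}A_n\Big).$$
Let $N'\to\infty$ and then $N\to\infty$. ∎

**Lemma 9.**

(a) *If $c$ is finite, then $c\le2^{\alpha-1}c$.*

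(b) *If $c>-\infty$, then $\overline B$ is an interval.*

*Proof.* (a) For $\eta>0$, the events $A_n=\{S_n\le(c+\eta)n^\alpha\}$ occur infinitely often. Split the first $n$ increments into groups of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. One group has sum at most $S_n/2$. So for one of these two sizes $m$,
$$P(S_m\le S_n/2\mid\mathcal E_n)\ge1/2 .$$
Apply Lemma 8 with $\kappa=1/3$ and $H_m=\{S_m/m^\alpha\le2^{\alpha-1}(c+\eta)+\eta\}$. Then let $\eta\to0$.

(b) Suppose $\overline B$ is not an interval. Then it misses some real interval $[u,v]$ with $u<v$, and has points on both sides of it. So $S_n/n^\alpha$ infinitely often passes from above $v$ to below $u$ in one step. With $K=|u|$ and $\delta=(v-u)/2$, the events
$$A_n=\Big\{S_n\le Kn^\alpha,\ \min_{i\le n}X_i\le-\delta n^\alpha\Big\}\in\mathcal E_n$$
therefore occur infinitely often.

Fix an integer $k\ge2$ so large that $K/k-(1-1/k)\delta\le-\delta/2$. Condition on $\mathcal E_n$ and suppose that $A_n$ holds. Mark one minimal increment. Its value is $-z$, where $z\ge\delta n^\alpha$, and the other $n-1$ increments have sum at most $Kn^\alpha+z$.

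Split these other increments at random into $k$ groups whose sizes differ by at most one. Some group has sum at most $(Kn^\alpha+z)/k$. Hence, for one of the group sizes, call it $m-1$, a uniform subset of that size satisfies this bound with probability at least $1/k$. For large $n$ we have $n/k\le m\le2n/k$.

The marked increment is among the first $m$ with probability $m/n\ge1/k$. Given this, the other $m-1$ form a uniform subset of the unmarked increments. Thus, with conditional probability at least $k^{-2}$,
$$S_m\le\frac{Kn^\alpha+z}k-z\le-\frac\delta2n^\alpha\le-\frac\delta2\Big(\frac k2\Big)^\alpha m^\alpha .$$
Lemma 8 gives $c\le-(\delta/2)(k/2)^\alpha$. Letting $k\to\infty$ contradicts $c>-\infty$. ∎

### 4.2 No other sets occur

For $\alpha\le1/2$ this follows from Theorem 1. Let $\alpha>1/2$, and suppose that $\overline B$ does not contain both $\pm\infty$. After a reflection we may assume $c>-\infty$. By Lemma 9(b), $\overline B=[c,c']$ for some $c'$.

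* If $c=\infty$, then $\overline B=\{\infty\}$.
* If $c<c'=\infty$, then Lemma 9(a) gives $c\le0$ for $\alpha<1$ and $c\ge0$ for $\alpha>1$.
* If $c'<\infty$, then $X_n/n^\alpha$ is almost surely bounded, so $E|X|^{1/\alpha}<\infty$ by Borel–Cantelli. For $\alpha<1$ the strong law also forces $EX=0$. The Marcinkiewicz–Zygmund strong law then gives $\overline B=\{0\}$.

### 4.3 All listed sets occur

For $\alpha>1/2$, Theorem 2 gives every closed set containing $\pm\infty$. Theorem 2 with $\gamma(n)=n$ and $\mathcal C=\varnothing$ gives a walk with $\overline B=\{-\infty,\infty\}$ for all $\alpha\le1$. Simple random walk gives $\overline{\mathbb R}$ for $\alpha\le1/2$ and $\{0\}$ for $\alpha>1/2$.

If $P(X>x)=x^{-1/(2\alpha)}$ for $x\ge1$, then $P(\max_{i\le n}X_i\le n^{3\alpha/2})\le\exp(-n^{1/4})$. This is summable, so $\overline B=\{\infty\}$.

It remains to produce the half-lines. Examples of this kind are known from [M] and from one-sided laws of the iterated logarithm [P]. We include a proof for completeness.

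Put $\beta=1/\alpha\in(0,2)\setminus\{1\}$. Let $X$ be bounded below, with $X\ge0$ if $\beta<1$ and $EX=0$ if $\beta>1$. Let $P(X>x)\sim x^{-\beta}\ell(x)$, where $\ell$ is one of
$$\ell_0(x)=1/\log x,\qquad\ell_1(x)=(\log\log x)^{1-\beta}.$$
In both cases $E|X|^\beta=\infty$. By §4.2, $\overline B=[c,\infty]$ whenever $c$ is finite. We show that $c=0$ for $\ell_0$, and that $c$ is finite and nonzero for $\ell_1$. Rescaling $X$ then gives all the listed half-lines.

We use two classical facts. First, $S_n/(n\ell(n))^\alpha$ is tight, by the stable limit theorem. Second, by [BGT, Theorem 8.1.6],
$$\log E\mathrm e^{-sX}\sim-\Gamma(1-\beta)\,s^\beta\ell(1/s)\qquad(s\downarrow0).$$
Write $Y_n=S_n/n^\alpha$ and $L_n=\log\log n$. For every $t>0$ it follows that
$$\frac1{L_n}\log E\mathrm e^{-tL_nY_n}\longrightarrow\Lambda(t):=\begin{cases}0,&\ell=\ell_0,\\-\Gamma(1-\beta)\,t^\beta,&\ell=\ell_1.\end{cases}\tag{16}$$

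**Lower bounds for $c$.** If $\beta>1$, Doob's inequality gives, for $x>0$,
$$P\Big(\min_{j\le n}S_j\le-xn^\alpha\Big)\le(\log n)^{-tx+\Lambda(t)+o(1)}.$$
Borel–Cantelli along $n=2^i$ shows that $c\ge-2^\alpha x$ whenever $tx-\Lambda(t)>1$. Thus $c\ge0$ for $\ell_0$, and $c>-\infty$ for $\ell_1$.

If $\beta<1$, then $c\ge0$ trivially. For $\ell_1$, choose $t$ with $\Lambda(t)=-3$. Then $P(Y_n\le1/t)\le(\log n)^{-2+o(1)}$. Borel–Cantelli along $n=2^i$ and the monotonicity of $S_n$ give $c>0$.

**Upper bounds for $c$.** For $\ell_0$, tightness gives $Y_n\to0$ in probability. Hence $c\le0$, and so $c=0$.

For $\ell_1$, put $y=-\Lambda'(t)$, which has the sign of $1-\beta$. Under the probability measure with density proportional to $\mathrm e^{-tL_nY_n}$, we have $Y_n\to y$ in probability. This follows from Chernoff's bound and (16) at $t\pm h$ for small $h$. Undoing the change of measure gives, for $0<\eta\le1$,
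$$P(|Y_n-y|\le\eta)\ge(\log n)^{\Lambda(t)+ty-t\eta+o(1)}.$$
Fix $t$ so small that $\Lambda(t)+ty-t>-1/2$.

Let $m_i=\lceil \mathrm e^{i^2}\rceil$ and $n_i=m_1+\dots+m_i$. The events
$$E_i=\{|S_{n_i}-S_{n_{i-1}}-ym_i^\alpha|\le\eta m_i^\alpha\}$$
are independent, and $P(E_i)\ge1/i$ for large $i$. By tightness, the events $E_i'=\{|S_{n_{i-1}}|\le\eta m_i^\alpha\}$ have probability tending to $1$. Also, $E_i'$ is independent of $(E_j)_{j\ge i}$. Decomposing according to the last $i\in[N,N']$ for which $E_i$ occurs gives
$$P\Big(\bigcup_{i=N}^{N'}(E_i\cap E_i')\Big)\ge\inf_{i\ge N}P(E_i')\cdot P\Big(\bigcup_{i=N}^{N'}E_i\Big).$$
Hence $E_i\cap E_i'$ occurs infinitely often almost surely. Since $n_i/m_i\to1$ and $\eta$ is arbitrary, $y\in\overline B$.

Thus $-\infty<c\le y<0$ when $\beta>1$, and $0<c\le y<\infty$ when $\beta<1$. This completes the proof of Theorem 3. ∎
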